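# Generic linear recurrences of large order attain every residue modulo most primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(u_n)$ be a nonzero integer linear recurrence whose characteristic polynomial has degree $d\ge 19$ and Galois group $S_d$. We prove unconditionally that $(u_n)$ attains every residue modulo $p$ for a set of primes of positive lower density, and that this lower density is $1-O((\log d)^4/d)$. Previously, even the statement that a positive proportion of primes divide some term was known in this generality only under the generalized Riemann hypothesis, with proportion $1/(d-1)$. For $d\ge58$ we prove a similar theorem modulo all powers of $p$, apart from primes of Wall–Sun–Sun type. For the Fibonacci sequence we show that the limiting density of attained residues can be arbitrarily small, answering a question of Bragman and Rowland, and we confine its limit points to an explicit list.

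## 1. Introduction

Call an integer sequence $u=(u_n)_{n\ge0}$ *complete modulo $m$* if it attains every residue modulo $m$. For a prime $p$, put
$$\operatorname{dens}_u(p)=\lim_{\nu\to\infty}p^{-\nu}\,\bigl|\{u_n \bmod p^\nu:n\ge0\}\bigr| .$$
Rowland and Yassawi [RY] gave a $p$-adic framework for studying this quantity when $u$ is a linear recurrence. Bragman and Rowland [BR] determined it for the Fibonacci sequence at each prime and asked how it varies with $p$. We study which residues a typical linear recurrence attains as $p$ varies.

### Previous results

The Fibonacci sequence is complete modulo no prime $p>7$ (Shah [Sh], Bruckner [Br]). It attains fewer than $\frac34(p+1)+\frac12\sqrt p$ residues (Javaheri [Ja]). Under the generalized Riemann hypothesis (GRH), Javaheri and Krylov [JK] proved that certain other Lucas sequences are complete modulo infinitely many primes.

For general recurrences, even the residue $0$ poses a classical problem: how many primes divide some term?

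* Pólya [Po] proved that there are infinitely many, outside degenerate cases.
* The general unconditional lower bounds for the number of such primes up to $x$ are logarithmic. A theorem of Shparlinski gives $\gg\log x/\log\log x$ (see [MSS, §2]), and Murty, Séguin and Stewart [MSS] obtained $\gg \log x$ in order two.
* Positive density is known unconditionally for special families [La, Ba], and under GRH for broad classes of order two [MS].
* For generic recurrences of higher order, Roskam [Ro] obtained positive lower density from an unproved generalization of Artin's primitive root conjecture.
* The strongest result we know is due to Järviniemi [Jä]. **Assuming GRH**, the prime divisors of a non-degenerate recurrence of order $d\ge3$ with Galois group $S_d$ have lower density at least $1/(d-1)$. He notes that his method gives no nontrivial lower bound for the number of residues attained, and that heuristics suggest $1-1/d!$ in place of $1/(d-1)$.

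### New results

All our results are unconditional. Densities are natural densities within the primes.

**Theorem 1.** *Let $f\in\mathbb Z[X]$ be monic of degree $d\ge19$ with Galois group $S_d$. Let $u$ be any integer sequence, not identically zero, satisfying the recurrence with characteristic polynomial $f$. Then the primes modulo which $u$ is complete have lower density at least $\delta_d$, where $\delta_d>0$ depends only on $d$ and*
$$\delta_d=1-O\!\left(\frac{(\log d)^4}{d}\right).$$
*The same lower bound holds for the primes dividing a nonzero term of $u$.*

For $d\ge19$ this removes GRH from the positivity of the density, and it replaces one residue by all residues. It also replaces a proportion tending to $0$ by one tending to $1$.

The density of primes of completeness cannot equal $1$. If a large prime $p$ splits $f$ completely, then the period of $u$ modulo $p$ divides $p-1$, so some residue is missed. These primes have density $1/d!$.

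Almost all monic integer polynomials of degree $d$ have group $S_d$. An explicit example is $X^d-X-1$ [Os], so Theorem 1 applies to every nonzero integer solution of
$$u_{n+d}=u_{n+1}+u_n\qquad(d\ge19).$$
For $d=2$ this is the Fibonacci recurrence.

We next pass to prime powers. For $p\nmid 2f(0)\operatorname{disc}f$, let $T$ be the order of $X$ modulo $(f,p)$. Call $p$ a *Wall–Sun–Sun prime for $f$* if $X^T$ is congruent to an integer modulo $(f,p^2)$. For $f=X^2-X-1$ we have $X^T\equiv F_TX+F_{T-1}\pmod f$, so this is the usual notion, which also governs the formula in [BR].

**Theorem 2.** *In Theorem 1, suppose that $d\ge58$. There is a set of primes whose lower density is positive and is $1-O((\log d)^8/d)$, with the following property. If $p$ belongs to the set and is not a Wall–Sun–Sun prime for $f$, then $u$ is complete modulo every power of $p$. In particular, $\operatorname{dens}_u(p)=1$.*

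The Wall–Sun–Sun condition consists of $d-1$ congruences modulo $p$. One therefore expects only finitely many such primes when $d\ge3$, but we prove nothing about their frequency.

The Fibonacci sequence $F$ behaves very differently. Bragman and Rowland asked whether $\operatorname{dens}_F(p)$ can be arbitrarily small, and what its limit points are.

**Theorem 3.** *Zero is a limit point of the numbers $\operatorname{dens}_F(p)$. Every other limit point belongs to*
$$\Bigl\{\frac1t-\frac1{4t^2}:t\ge1\Bigr\}\cup\Bigl\{\frac3{2t}-\frac1{2t^2}:t\ge2\text{ even}\Bigr\}.$$

We do not claim that the listed values occur. The existence of any nonzero limit point would imply that infinitely many primes are not Wall–Sun–Sun primes, which is open. We also leave open the analogue of Theorem 1 for $3\le d\le18$.

### Method

The earlier density theorems for generic recurrences need multiplicative orders of almost maximal size, which is where the unproved hypotheses enter. We need only orders of size about $p^{1/2}$. There are three steps.

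1. We evaluate $u$ at indices that are polynomials in $p$. Suitable polynomials let us vary the contributions of the irreducible factors of $f \bmod p$ independently.
2. Frobenius identifies each contribution with the reduction of a power sum in $r$ independent integer variables, defined in characteristic zero. Here $r$ can be nearly the degree of the factor. This gives about $p^{r/(r+1)}$ values for almost all $p$.
3. One further parameter dilates these value sets by different scalars. For most dilations, the sum of three or four of the sets is all of $\mathbb F_p$.

Several ingredients have precedents. Counting prime factors of numbers of small height is the classical way to bound multiplicative orders [Ma, GM, EM], and it has been applied to value sets of sparse sequences [Ga]. The dilation parameter is the norm substitution used in [Jä]. Lemma 7 is a Fourier argument in the style of [Sá, Vi].

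## 2. A criterion in terms of Frobenius

In Sections 2–5, $f\in\mathbb Z[X]$ is monic and squarefree of degree $d$, with $f(0)f(1)\ne0$. It need not be irreducible. Let $R$ be its set of roots, $L$ its splitting field, and $G=\operatorname{Gal}(L/\mathbb Q)$. Let $u$ be an integer recurrence with minimal polynomial $f$. Then
$$u_n=\sum_{\alpha\in R}c_\alpha\alpha^n,\qquad c_\alpha\in L^\times,\qquad \tau(c_\alpha)=c_{\tau\alpha}\quad(\tau\in G).$$
We make the following assumption.

**(H)** *If $\prod_{\alpha\in R}\alpha^{m_\alpha}=1$ with $m_\alpha\in\mathbb Z$ and $\sum m_\alpha=0$, then every $m_\alpha$ is $0$.*

By taking powers, a nontrivial product with $\sum m_\alpha=0$ cannot be a root of unity either.

We discard the finitely many primes that divide $2f(0)f(1)\operatorname{disc}f$ or lie below a prime of $L$ at which some $c_\alpha$ is not a unit. For $\sigma\in G$, let $\mathcal P_\sigma$ be the set of remaining primes $p$ that lie below a prime $\mathfrak P$ of $L$ with Frobenius element $\sigma$. Fix one such $\mathfrak P$ for each $p$. By Chebotarev's theorem, the density of $\mathcal P_\sigma$ is the proportion of elements of $G$ conjugate to $\sigma$. In Sections 2–5, implied constants may depend on $f$, $u$, $\sigma$ and other fixed parameters.

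Let $C_1,\dots,C_s$ be the cycles of $\sigma$ on $R$, including fixed points, and let $d_i=|C_i|$. Assume $s\ge2$. Define
$$Q_i(X)=\prod_{i'\ne i}(X^{d_{i'}}-1),\qquad r_i=\bigl|\{\zeta\in\mathbb C:\zeta^{d_i}=1,\ Q_i(\zeta)\ne0\}\bigr|.$$
If $d_i$ divides the length of another cycle, then $r_i=0$. Otherwise every primitive $d_i$-th root of unity is counted, so $r_i\ge\varphi(d_i)$. If $d_i$ is coprime to all the other lengths, then $r_i=d_i-1$.

Call $I\subseteq\{1,\dots,s\}$ *admissible* if $q=|I|$ is $3$ or $4$ and
$$\sum_{i\in I}\frac1{r_i+1}<\frac{q-2}{2}. \tag{1}$$
This forces $r_i\ge1$ for all $i\in I$.

**Theorem 4.** *Assume (H).*

*(a) Suppose that $\sigma$ has an admissible set. Then there is $\theta<1$ such that $u$ is complete modulo all but $O(x^\theta)$ of the primes $p\le x$ in $\mathcal P_\sigma$.*

*(b) Suppose that $\sigma$ has two disjoint admissible sets, and that $r_{i_0}\ge1$ for some index $i_0$ outside both. Then there is $\theta<1$ such that, for all but $O(x^\theta)$ of the primes $p\le x$ in $\mathcal P_\sigma$, either $u$ is complete modulo every power of $p$ or $p$ is a Wall–Sun–Sun prime for $f$.*

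### Separating the cycles

For $g=\sum g_\nu X^\nu\in\mathbb Z[X]$ and $\alpha\in R$, write $\alpha^{g(\sigma)}=\prod_\nu\sigma^\nu(\alpha)^{g_\nu}\in L^\times$. For $p\in\mathcal P_\sigma$ we have
$$\alpha^{g(p)}\equiv\alpha^{g(\sigma)}\pmod{\mathfrak P}. \tag{2}$$
The sequence $u$ is purely periodic modulo $p$, so we may allow negative indices when working modulo $p$.

Let $m=\operatorname{lcm}(d_1,\dots,d_s)$, and put
$$E(X)=1+X+\dots+X^{m-1},\qquad b_i=\Bigl(\prod_{\alpha\in C_i}\alpha\Bigr)^{m/d_i}.$$
Then $\alpha^{E(\sigma)}=b_i$ for every $\alpha\in C_i$. Each $b_i$ is a monomial of total degree $m$ in the roots. So (H) shows that $b_i/b_{i'}$ is not a root of unity when $i\ne i'$.

For $j,y\in\mathbb Z$ define
$$z_i(j,y)=\sum_{\alpha\in C_i}c_\alpha\,\alpha^{\,j+Q_i(p)y}\bmod\mathfrak P,\qquad A_i(j)=\{z_i(j,y):y\in\mathbb Z\}.$$
Both $b_i$ and the sum defining $z_i(j,y)$ are fixed by $\sigma$. Their reductions therefore lie in $\mathbb F_p$.

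If $\alpha\in C_i$ and $i'\ne i$, then $p^{d_i}-1$ divides $Q_{i'}(p)$, so $\alpha^{Q_{i'}(p)}\equiv1 \pmod{\mathfrak P}$. Together with (2), this gives the basic identity: for all integers $j,k,y_1,\dots,y_s$,
$$u_{\,j+kE(p)+Q_1(p)y_1+\dots+Q_s(p)y_s}=\sum_{i=1}^s b_i^k\,z_i(j,y_i)\qquad\text{in }\mathbb F_p. \tag{3}$$
Thus, for every $j$ and $k$, the sequence $u$ attains every element of the sumset $\sum_i b_i^kA_i(j)$.

## 3. Each cycle contributes many values

We use two known facts. First, let $h$ be the absolute logarithmic Weil height. Since $h(\xi)=h(1/\xi)$, a nonzero $\xi\in L$ has positive valuation at no more than
$$[L:\mathbb Q]\,h(\xi)/\log 2 \tag{4}$$
primes of $L$.

The second is the theorem of Evertse, Schlickewei and Schmidt [ESS, Theorem 1.1].

> Let $\Gamma\subseteq(\mathbb C^\times)^n$ be a subgroup of finite rank $r$, and let $a_1,\dots,a_n\in\mathbb C^\times$. The equation $a_1x_1+\dots+a_nx_n=1$ has at most $\exp((6n)^{3n}(r+1))$ solutions in $\Gamma$ for which no nonempty subsum on the left vanishes.

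It is important that this bound does not depend on the coefficients.

**Lemma 5.** *Suppose $r=r_i\ge1$. Let $\mathcal M\cong\mathbb Z^r$ be the group of integer polynomials of degree less than $r$. For $\alpha\in C_i$ and $g\in\mathcal M$, put*
$$\chi_\alpha(g)=\alpha^{(Q_ig)(\sigma)},\qquad\gamma_\alpha=\chi_\alpha(1)=\alpha^{Q_i(\sigma)}.$$
*Then each homomorphism $\chi_\alpha:\mathcal M\to L^\times$ is injective. For distinct $\alpha,\beta\in C_i$, the ratio $\gamma_\beta/\gamma_\alpha$ is not a root of unity.*

*Proof.* Let $P\in\mathbb Z[X]$ satisfy $P(1)=0$. Reduce $P$ modulo $X^{d_i}-1$ and apply (H) to the distinct roots $\alpha,\sigma\alpha,\dots,\sigma^{d_i-1}\alpha$. This shows that $\alpha^{P(\sigma)}$ is a root of unity only if $X^{d_i}-1$ divides $P$.

We have $Q_i(1)=0$. So if $\chi_\alpha(g)=1$, then $g$ vanishes at the $r$ roots of unity counted by $r_i$. As $\deg g<r$, this gives $g=0$.

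Write $\beta=\sigma^\nu\alpha$ with $0<\nu<d_i$. Then $\gamma_\beta/\gamma_\alpha=\alpha^{P(\sigma)}$ with $P=(X^\nu-1)Q_i$. Since $r_i\ge1$, this polynomial is nonzero at a primitive $d_i$-th root of unity, so it is not divisible by $X^{d_i}-1$. ∎

**Lemma 6.** *Fix $j\in\mathbb Z$. For every $Y\ge1$, all but $O(Y)$ primes $p\in\mathcal P_\sigma$ have both of the following properties.*

1. *$|A_i(j)|\gg Y^{r_i/(r_i+1)}$ for every $i$ with $r_i\ge1$.*
2. *For all $i\ne i'$, the order of $b_i/b_{i'}$ in $\mathbb F_p^\times$ is at least $Y^{1/2}$.*

*Proof.* If property 2 fails, then $\mathfrak P$ divides one of the nonzero numbers $b_i^n-b_{i'}^n$ with $1\le n<Y^{1/2}$. Such a number has height $O(n)$. By (4), this excludes $O(Y)$ primes.

For property 1 we may assume that $Y$ is large, because $A_i(j)$ is nonempty. Fix $i$ with $r=r_i\ge1$, and note that $|C_i|\ge2$. Put $N=\lfloor Y^{1/(r+1)}\rfloor$. Let $\mathcal B\subset\mathcal M$ consist of the $N^r$ polynomials with coefficients in $\{0,\dots,N-1\}$. With $a_\alpha=c_\alpha\alpha^j$, define
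$$Z(g)=\sum_{\alpha\in C_i}a_\alpha\chi_\alpha(g)\in L,\qquad \mathcal Z=Z(\mathcal B).$$
The set $\mathcal Z$ does not depend on $p$. By (2), $Z(g)$ reduces to $z_i(j,g(p))$. So the reduction of $\mathcal Z$ modulo $\mathfrak P$ is contained in $A_i(j)$.

*Step 1: $|\mathcal Z|\gg N^r$.* Suppose $Z(g)=\xi\ne0$. Choose a minimal subset $J\subseteq C_i$ such that $\sum_{\alpha\in J}a_\alpha\chi_\alpha(g)=\xi$. By minimality, no nonempty subsum vanishes. By [ESS], the tuple $(\chi_\alpha(g))_{\alpha\in J}$ has $O(1)$ possible values, uniformly in $\xi$. By Lemma 5 the tuple determines $g$. There are $O(1)$ choices of $J$, so $Z$ takes each nonzero value $O(1)$ times.

Now suppose $Z(g)=0$. Fix $\alpha\in C_i$ and divide by the corresponding term:
$$\sum_{\beta\in C_i\setminus\{\alpha\}}\Bigl(-\frac{a_\beta}{a_\alpha}\Bigr)\frac{\chi_\beta(g)}{\chi_\alpha(g)}=1.$$
The same argument shows that, for some $\beta\neq\alpha$, the ratio $\chi_\beta(g)/\chi_\alpha(g)$ lies in a fixed finite set. Since $\gamma_\beta/\gamma_\alpha$ is not a root of unity, this ratio and the nonconstant coefficients of $g$ determine the constant coefficient. Hence $Z$ has $O(N^{r-1})$ zeros in $\mathcal B$. It follows that $N^r\ll|\mathcal Z|\le N^r$.

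*Step 2: reduction modulo $\mathfrak P$.* Let $M(p)$ be the number of unordered pairs of distinct elements of $\mathcal Z$ that are congruent modulo $\mathfrak P$. A difference of two distinct elements of $\mathcal Z$ is nonzero and has height $O(N)$. By (4),
$$\sum_{p\in\mathcal P_\sigma}M(p)\ll N|\mathcal Z|^2.$$
So the number of primes with $M(p)>|\mathcal Z|/2$ is $\ll N|\mathcal Z|\le N^{r+1}\le Y$. For every other prime,
$$|A_i(j)|\ge|\mathcal Z|-M(p)\ge|\mathcal Z|/2\gg Y^{r/(r+1)}.\qquad∎$$

## 4. Covering all residues

**Lemma 7.** *Let $p$ be a prime and $q\in\{3,4\}$. Let $A_1,\dots,A_q\subseteq\mathbb F_p$ be nonempty, let $b_1,\dots,b_q\in\mathbb F_p^\times$, and let $K$ be a positive integer. Suppose that $b_i/b_{i'}$ has order at least $K$ whenever $i\ne i'$. Then the number of integers $k\in[0,K)$ with $b_1^kA_1+\dots+b_q^kA_q\ne\mathbb F_p$ is at most*
$$K\left(\frac{p^q}{K^{q-2}\,|A_1|\cdots|A_q|}\right)^{1/2}.$$

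*Proof.* Put $e_p(a)=\exp(2\pi\sqrt{-1}\,a/p)$ and $\Phi_i(t)=|A_i|^{-1}\sum_{a\in A_i}e_p(ta)$. Then $\Phi_i(0)=1$, and Parseval's identity gives $\sum_t|\Phi_i(t)|^2=p/|A_i|$.

If some $a$ is missing from $\sum_i b_i^kA_i$, then orthogonality gives
$$\sum_{t\in\mathbb F_p}e_p(-ta)\prod_i\Phi_i(tb_i^k)=0.$$
The term $t=0$ equals $1$, so $\sum_{t\ne0}\prod_i|\Phi_i(tb_i^k)|\ge1$. The number of such $k$ is therefore at most
$$\Sigma=\sum_{0\le k<K}\ \sum_{t\ne0}\ \prod_{i=1}^q|\Phi_i(tb_i^k)|.$$

For $i\ne i'$, the map $(t,k)\mapsto(tb_i^k,tb_{i'}^k)$ is injective on this range of summation. Indeed, the ratio of the two coordinates determines $k$, and then $t$ is determined. Hence
$$\sum_{k,t}|\Phi_i(tb_i^k)|^2\,|\Phi_{i'}(tb_{i'}^k)|^2\le\frac{p^2}{|A_i||A_{i'}|}.$$
We also have $\sum_{k,t}|\Phi_3(tb_3^k)|^2\le Kp/|A_3|$.

Apply Cauchy–Schwarz to $\Sigma$, grouping the factors as $\{1,2\},\{3\}$ if $q=3$ and as $\{1,2\},\{3,4\}$ if $q=4$. In both cases $\Sigma^2\le K^{4-q}p^q/\prod_i|A_i|$, which is the stated bound. ∎

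Let $I$ be admissible and $q=|I|$. By (1), every $\theta<1$ sufficiently close to $1$ satisfies
$$2\eta:=\theta\Bigl(\frac{q-2}2+\sum_{i\in I}\frac{r_i}{r_i+1}\Bigr)-q>0. \tag{5}$$

**Proposition 8.** *Fix $j\in\mathbb Z$, an admissible set $I$, and $\theta<1$ satisfying (5). Put $K=\lfloor x^{\theta/2}\rfloor$. For all but $O(x^\theta)$ primes $p\le x$ in $\mathcal P_\sigma$, the equality*
$$\sum_{i\in I}b_i^kA_i(j)=\mathbb F_p$$
*holds for all but $O(Kx^{-\eta})$ integers $k\in[0,K)$.*

*Proof.* Apply Lemma 6 with $Y=x^\theta$. For the primes $p\le x$ that it does not exclude, the hypotheses of Lemma 7 hold, and
$$\frac{p^q}{K^{q-2}\prod_{i\in I}|A_i(j)|}\ll x^{-2\eta}.\qquad∎$$

**Proof of Theorem 4(a).** Take $j=0$ and $x$ large. For each prime not excluded by Proposition 8, some $k$ satisfies $\sum_{i\in I}b_i^kA_i(0)=\mathbb F_p$. Adding the nonempty sets $b_i^kA_i(0)$ with $i\notin I$ leaves the sumset equal to $\mathbb F_p$. By (3), $u$ is complete modulo $p$. ∎

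## 5. Lifting to prime powers

Let $p\in\mathcal P_\sigma$, and let $T$ be the order of $X$ modulo $(f,p)$. Write
$$X^T\equiv1+pD(X)\pmod f,\qquad D=\sum_{\mu<d}D_\mu X^\mu\in\mathbb Z[X].$$
Then $p$ is a Wall–Sun–Sun prime for $f$ exactly when $D$ is constant modulo $p$. Define the integer sequence
$$v_n=\sum_{\mu<d}D_\mu u_{n+\mu}=\sum_{\alpha\in R}c_\alpha D(\alpha)\alpha^n.$$
Modulo $p$, both $u$ and $v$ have $T$ as a period.

**Lemma 9.** *If $p\nmid v_n$, then for every $\nu\ge1$ the sequence $u$ attains every residue modulo $p^\nu$ that is congruent to $u_n$ modulo $p$.*

*Proof.* Since $p$ is odd, the binomial theorem gives
$$X^{kTp^{\nu-1}}\equiv1+kp^\nu D(X)\pmod{(f,p^{\nu+1})}\qquad(k\ge0,\ \nu\ge1).$$
Hence
$$u_{n+kTp^{\nu-1}}\equiv u_n+kp^\nu v_n\pmod{p^{\nu+1}}.$$
As $k$ varies, we obtain all lifts of $u_n \bmod p^\nu$ to residues modulo $p^{\nu+1}$. At each new index, $v$ has the same nonzero value modulo $p$. The lemma follows by induction on $\nu$. ∎

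**Proof of Theorem 4(b).** Let $I$ and $I'$ be the two admissible sets. Choose $\theta<1$ satisfying (5) for both, and let $x$ be large. Apply Proposition 8 to both sets and to $j=0,1,\dots,d$. For all but $O(x^\theta)$ primes $p\le x$ in $\mathcal P_\sigma$, we obtain a single $k$ such that
$$\sum_{i\in I}b_i^kA_i(j)=\sum_{i\in I'}b_i^kA_i(j)=\mathbb F_p\qquad(0\le j\le d). \tag{6}$$

By Lemma 5, the numbers $\gamma_\alpha=\alpha^{Q_{i_0}(\sigma)}$, for $\alpha\in C_{i_0}$, are distinct from one another and from $1$. After excluding finitely many more primes, this remains true modulo $\mathfrak P$. The functions
$$y\mapsto1,\qquad y\mapsto\gamma_\alpha^y\quad(\alpha\in C_{i_0}) \tag{7}$$
on $\mathbb Z$ are then linearly independent over the residue field.

Let $p$ be a remaining prime, and suppose that $u$ is not complete modulo some power of $p$. By Lemma 9, there is $a\in\mathbb F_p$ such that, in $\mathbb F_p$,
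$$u_n=a\ \Longrightarrow\ v_n=0. \tag{8}$$
We show that $D$ is constant modulo $p$.

Fix $j\in\{0,\dots,d\}$. Define $z_i^*(j,y)$ in the same way as $z_i(j,y)$, with $c_\alpha D(\alpha)$ in place of $c_\alpha$. Put
$$W_i=\bigl\{\bigl(b_i^kz_i(j,y),\ b_i^kz_i^*(j,y)\bigr):y\in\mathbb Z\bigr\}\subseteq\mathbb F_p^2,$$
$$U=\sum_{i\in I}W_i,\qquad W=W_{i_0},\qquad V=\sum_{i\notin I\cup\{i_0\}}W_i.$$
Identity (3) also holds for $v$, with $z_i^*$ in place of $z_i$. So every point of $U+V+W$ has the form $(u_n,v_n)$. By (8), the only such point with first coordinate $a$ is $P=(a,0)$. By (6), the first coordinate maps each of $U$ and $V$ onto $\mathbb F_p$.

Take $w=(w_1,w_2)\in W$ and $\xi\in\mathbb F_p$. There is a point of $U$ with first coordinate $\xi$, and there is a point of $V$ with first coordinate $a-w_1-\xi$. Any two such points have sum $P-w$, so each is unique. It follows that $|U|=|V|=p$ and
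$$U+w=P-V\qquad\text{for every }w\in W. \tag{9}$$
In particular, $U$ is invariant under translation by every element of $W-W$.

By (2), $z_{i_0}(j,y)=\sum_{\alpha\in C_{i_0}}c_\alpha\alpha^j\gamma_\alpha^y$ in the residue field. This is not constant in $y$, by the independence of the functions (7). So $W-W$ contains a vector $(\xi,\lambda\xi)$ with $\xi\ne0$. Since $U$ has $p$ points and is invariant under this vector, $U$ is a line of slope $\lambda$. By (9), $V$ is a line of slope $\lambda$, and $W$ lies in a line of slope $\lambda$.

The last assertion says that
$$\sum_{\alpha\in C_{i_0}}c_\alpha\alpha^j\bigl(D(\alpha)-\lambda\bigr)\gamma_\alpha^y$$
is constant in $y$. By the independence of (7) again, $D(\alpha)\equiv\lambda\pmod{\mathfrak P}$ for $\alpha\in C_{i_0}$. In particular, $\lambda$ does not depend on $j$.

The set $U+V+W$ is the line of slope $\lambda$ through $P$. Taking all $y_i=0$, we get $v_n=\lambda(u_n-a)$ for $n=j+kE(p)$. Thus
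$$\sum_{\alpha\in R}c_\alpha\bigl(D(\alpha)-\lambda\bigr)\alpha^n+\lambda a\cdot1^n\equiv0\pmod{\mathfrak P}$$
for $d+1$ consecutive integers $n$. The $d+1$ elements of $R\cup\{1\}$ are distinct and nonzero modulo $\mathfrak P$. The Vandermonde determinant therefore gives $D(\alpha)\equiv\lambda$ for all $\alpha\in R$. Since $\deg D<d$, the polynomial $D$ is constant modulo $p$. ∎

## 6. The symmetric group

**Lemma 10.** *If $f$ has degree $d\ge5$ and Galois group $S_d$, then (H) holds.*

*Proof.* Suppose $\prod\alpha^{m_\alpha}=1$, where the $m_\alpha$ have sum zero and are not all zero. Choose roots $\alpha,\beta$ with $n=m_\alpha-m_\beta>0$. Applying the transposition $(\alpha\ \beta)$ to the relation and dividing gives $\alpha^n=\beta^n$. By double transitivity, all roots have the same $n$-th power $c$, which is then rational. So $f$ divides $X^n-c$ and has solvable Galois group, a contradiction. ∎

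**Lemma 11.** *Fix $k\ge1$. All but a proportion $O_k((\log d)^{k+1}/d)$ of the permutations in $S_d$ have at least $k$ cycles with $r_i\ge6$.*

*Proof.* We have $\varphi(\ell)\ge6$ for $\ell\ge13$. So it suffices to find $k$ cycles, each of length at least $13$ and with length not dividing that of any other cycle.

Take a uniformly random permutation. Reveal its cycles one at a time, always starting from the least unused point. Let $\ell_i$ be the length of the $i$-th cycle, and put $n_0=d$ and $n_i=n_{i-1}-\ell_i$. Given the first $i-1$ cycles, the permutation of the remaining points is uniform. If $n_{i-1}>0$, then $\ell_i$ is uniform on $\{1,\dots,n_{i-1}\}$. So each possible sequence $(\ell_1,\dots,\ell_i)$ has probability
$$\frac1{d\,n_1\cdots n_{i-1}}. \tag{10}$$
Put $H=\sum_{n\le d}1/n$. Summing (10) over $n_1,\dots,n_{i-1}$ gives, for each $\ell$,
$$\Pr(\ell_i=\ell)\le H^{i-1}/d,\qquad\Pr(\text{there are exactly }i\text{ cycles})\le H^{i-1}/d.$$
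Hence the probability that there are fewer than $k$ cycles, or that $\ell_i\le12$ for some $i\le k$, is $O_k(H^{k-1}/d)$.

Next fix $i\le k$. In a uniformly random permutation, the expected number of cycles of length $n$ is at most $1/n$. Given the first $i$ cycles, the probability that $\ell_i$ divides the length of a later cycle is thus at most $H/\ell_i$. Unconditionally it is at most
$$\sum_{\ell\le d}\frac{H^{i-1}}d\cdot\frac H\ell=\frac{H^{i+1}}d.$$

Finally, suppose that $\ell_i=\ell$ divides $\ell_j$ for a given $j<i$. Then $n_j\equiv n_{j-1}\pmod\ell$ and $n_j\ge\ell$. For fixed $n_{j-1}$, the sum of $1/n_j$ over these values is at most $H/\ell$. Summing (10) over the other $i-2$ variables and then over $\ell$, we find that $\Pr(\ell_i\mid\ell_j)\le H^i/d$.

Adding these bounds over $i,j\le k$ proves the lemma. ∎

**Proof of Theorem 1.** The polynomial $f$ is irreducible. So $f(0)f(1)\neq0$, and $f$ is the minimal polynomial of $u$. Lemma 10 gives (H).

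Let $\delta_d$ be the proportion of permutations in $S_d$ that have an admissible set. Since $x^\theta=o(x/\log x)$ for $\theta<1$, Theorem 4(a) and Chebotarev's theorem show that the primes of completeness have lower density at least $\delta_d$.

For $d\ge19$, take a permutation with cycles of lengths $3,4,5,7$ and with $d-19$ fixed points. The four cycles have $r_i+1=3,4,5,7$, and
$$\frac13+\frac14+\frac15+\frac17=\frac{389}{420}<1.$$
They form an admissible set, so $\delta_d>0$.

Any three cycles with $r_i\ge6$ form an admissible set, because $3/7<1/2$. Lemma 11 with $k=3$ gives $\delta_d=1-O((\log d)^4/d)$.

Finally, suppose $p\nmid f(0)$ and $u$ is complete modulo $p$. By periodicity, $p$ divides every term along some progression $n_0+T\mathbb N$. The numbers $\alpha^T$ are distinct by (H), so by the Vandermonde determinant these terms are not all zero. ∎

**Proof of Theorem 2.** For $d\ge58$, take a permutation with cycles of lengths $2,3,5,7,11,13,17$ and with $d-58$ fixed points. Each of the seven cycles has $r_i=d_i-1$. Since
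$$\frac13+\frac1{13}+\frac1{17}=\frac{311}{663}<\frac12,\qquad\frac15+\frac17+\frac1{11}=\frac{167}{385}<\frac12,$$
there are two disjoint admissible sets. The $2$-cycle lies outside both and has $r_i=1$. So Theorem 4(b) applies to a positive proportion of $S_d$.

It also applies to every permutation that has seven cycles with $r_i\ge6$. By Lemma 11, these make up a proportion $1-O((\log d)^8/d)$ of $S_d$. Chebotarev's theorem completes the proof. ∎

## 7. The Fibonacci sequence: proof of Theorem 3

Let $p>5$, $\epsilon=(\frac p5)$ and $e=\nu_p(F_{p-\epsilon})$. Let $\pi(p)$ be the period of $F$ modulo $p$, and let $\Omega\subseteq\mathbb F_p$ be its set of values. Bragman and Rowland [BR, Theorem 1 and §2] prove that
$$\operatorname{dens}_F(p)=\frac{N(p)}{p^e}+\frac{Z(p)}{2p^{2e-1}(p+1)}>0.$$
Here $0\le Z(p)\le2$, and $N(p)$ counts the residues $F_n\bmod p^e$ for $0\le n<\pi(p)$, with at most two indices omitted. Also $\pi(p)\le2(p+1)$. Consequently
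$$\operatorname{dens}_F(p)=\begin{cases}|\Omega|/p+O(1/p)&\text{if }e=1,\\ O(1/p)&\text{if }e\ge2.\end{cases} \tag{11}$$

Let $\phi$ be the class of $X$ in the algebra $\mathbb F_p[X]/(X^2-X-1)$, and put $\sqrt5=2\phi-1$. The group $\mathbb T$ of elements of norm $1$ is cyclic of order $p-\epsilon$. Let $t$ be the index of $\Gamma=\langle\phi^2\rangle$ in $\mathbb T$. Since $\phi$ has norm $-1$, we have $\pi(p)=2|\Gamma|$, and so
$$0<\operatorname{dens}_F(p)\le\frac{\pi(p)}p\le\frac{2(p+1)}{tp}. \tag{12}$$

For each $n$, infinitely many primes split completely in the number field generated by the $n$-th roots of unity and an $n$-th root of the golden ratio. For these primes $\mathbb T\cong\mathbb F_p^\times$, $n\mid p-1$, and $\phi^2$ is an $n$-th power in $\mathbb T$. Hence $n\mid t$. By (12), zero is a limit point.

Now take a sequence of distinct primes along which $\operatorname{dens}_F(p)$ has a nonzero limit. By (11) and (12), we may pass to a subsequence on which $e=1$ and $t$ is constant. Put $\kappa=2$ if $-1\in\Gamma$, and $\kappa=1$ otherwise. We may assume that $\kappa$ is constant and that $p\nmid 2t$. If $\kappa=1$, then $|\Gamma|$ is odd, so $t$ is even.

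Let $\psi(y)=(y-\bar y)/\sqrt5$, where the bar denotes conjugation. Binet's formula gives
$$\Omega=\Omega_0\cup\Omega_1,\qquad\Omega_0=\psi(\Gamma),\qquad\Omega_1=\psi(\phi\Gamma).$$
Among elements of a given norm, the fibres of $\psi$ are the sets $\{y,-\bar y\}$, and at most two of these are singletons. We have $-\bar y=-1/y$ on $\Gamma$, and $-\bar y=1/y$ on $\phi\Gamma$. So, apart from $O(1)$ points, $\psi$ is $\kappa$-to-one on $\Gamma$ and two-to-one on $\phi\Gamma$. Therefore
$$|\Omega_0|=\frac p{\kappa t}+O(1),\qquad|\Omega_1|=\frac p{2t}+O(1).$$

The map $x\mapsto x^t$ is $t$-to-one from $\mathbb T$ onto $\Gamma$. Hence
$$\bigl|\{(x,y)\in\mathbb T^2:\psi(x^t)=\psi(\phi y^t)\}\bigr|=2\kappa t^2\,|\Omega_0\cap\Omega_1|+O_t(1). \tag{13}$$
The left side counts the $\mathbb F_p$-points of a curve whose degree is bounded in terms of $t$. Over $\overline{\mathbb F}_p$, after rescaling $y$, this curve is
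$$x^t-x^{-t}=y^t+y^{-t},\qquad xy\ne0.$$

The curve is absolutely irreducible. To see this, note that $z=x^t-x^{-t}$ and $z=y^t+y^{-t}$ define tame Galois covers of the $z$-line, each of degree $2t$. Their finite branch points are $\pm2\sqrt{-1}$ and $\pm2$ respectively. A common subcover is tame and unramified outside $\infty$, so it is trivial by the Riemann–Hurwitz formula. The two covers are therefore linearly disjoint, and their fibre product is irreducible.

By Weil's bound, the left side of (13) is $p+O_t(\sqrt p)$. Inclusion–exclusion now gives
$$\frac{|\Omega|}p=\frac1{\kappa t}+\frac1{2t}-\frac1{2\kappa t^2}+O_t(p^{-1/2}).$$
By (11), the cases $\kappa=2$ and $\kappa=1$ give the two families in Theorem 3. ∎

## References

[Ba] C. Ballot, *Density of prime divisors of linear recurrences*, Mem. Amer. Math. Soc. 115 (1995), no. 551.

[BR] N. Bragman and E. Rowland, *Limiting density of the Fibonacci sequence modulo powers of a prime*, arXiv:2202.00704.

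[Br] G. Bruckner, *Fibonacci sequence modulo a prime $p\equiv3 \pmod 4$*, Fibonacci Quart. 8 (1970), 217–220.

[EM] P. Erdős and M. R. Murty, *On the order of $a \pmod p$*, CRM Proc. Lecture Notes 19 (1999), 87–97.

[ESS] J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, *Linear equations in variables which lie in a multiplicative group*, Ann. of Math. 155 (2002), 807–836.

[Ga] V. C. García, *On the distribution of sparse sequences in prime fields and applications*, J. Théor. Nombres Bordeaux 25 (2013), 317–329.

[GM] R. Gupta and M. R. Murty, *A remark on Artin's conjecture*, Invent. Math. 78 (1984), 127–130.

[Jä] O. Järviniemi, *Positive lower density for prime divisors of generic linear recurrences*, Math. Proc. Cambridge Philos. Soc. (2023), doi:10.1017/S0305004123000257; arXiv:2102.04042.

[Ja] M. Javaheri, *Upper bound residues of the Fibonacci sequence modulo primes*, Fibonacci Quart. 60 (2022), 48–51.

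[JK] M. Javaheri and N. A. Krylov, *Complete generalized Fibonacci sequences modulo primes*, arXiv:1812.01048.

[La] J. C. Lagarias, *The set of primes dividing the Lucas numbers has density 2/3*, Pacific J. Math. 118 (1985), 449–461.

[Ma] C. R. Matthews, *Counting points modulo $p$ for some finitely generated subgroups of algebraic groups*, Bull. London Math. Soc. 14 (1982), 149–154.

[MS] P. Moree and P. Stevenhagen, *A two-variable Artin conjecture*, J. Number Theory 85 (2000), 291–304.

[MSS] M. R. Murty, F. Séguin and C. L. Stewart, *A lower bound for the two-variable Artin conjecture and prime divisors of recurrence sequences*, J. Number Theory 194 (2019), 8–29; arXiv:1711.06410.

[Os] H. Osada, *The Galois groups of the polynomials $X^n+aX^l+b$*, J. Number Theory 25 (1987), 230–238.

[Po] G. Pólya, *Arithmetische Eigenschaften der Reihenentwicklungen rationaler Funktionen*, J. Reine Angew. Math. 151 (1921), 1–31.

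[Ro] H. Roskam, *Prime divisors of linear recurrences and Artin's primitive root conjecture for number fields*, J. Théor. Nombres Bordeaux 13 (2001), 303–314.

[RY] E. Rowland and R. Yassawi, *$p$-adic asymptotic properties of constant-recursive sequences*, Indag. Math. 28 (2017), 205–220.

[Sá] A. Sárközy, *On sums and products of residues modulo $p$*, Acta Arith. 118 (2005), 403–409.

[Sh] A. P. Shah, *Fibonacci sequence modulo $m$*, Fibonacci Quart. 6 (1968), 139–141.

[Vi] L. A. Vinh, *The Szemerédi–Trotter type theorem and the sum-product estimate in finite fields*, European J. Combin. 32 (2011), 1177–1181.
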